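\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Mt}{\mathsf{M}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Justification of the Point Dynamics for the Keller--Segel Equation with Saturated Flux}
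\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that concentrated solutions of the planar Keller--Segel equation with saturated chemotactic flux converge, at an algebraic rate, to the point dynamics which Vel\'azquez \cite{V1} derived formally in 2004. In this limit the aggregates absorb a diffuse background and move with a mobility that depends on their mass. The result allows any number of aggregates, of arbitrary supercritical masses and initial shapes, and it holds up to the first singular time of the limit system.
\end{abstract}

\section{Introduction}
\subsection{Keller--Segel Equation with Saturated Flux}
The \emph{Keller--Segel equation} on the plane is
\begin{equation}\label{eq:KS}
\p_tu=\Delta u-\nabla\cdot(u\,K*u),\qquad K(x)=-\frac{x}{2\pi|x|^2}.
\end{equation}
It describes a density $u\ge0$ of cells which diffuse and climb the gradient of a chemical that they emit \cite{KS}. Solutions of mass less than $8\pi$ are global, while solutions of larger mass and finite second moment blow up \cite{JL,BDP}. At the blow-up time, part of the density collapses to Dirac masses \cite{HV,SS}, and the equation does not say how these aggregates evolve.

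To describe their evolution, Vel\'azquez \cite{V1,V2} let the chemotactic flux saturate at high density:
\begin{equation}\label{eq:sat}
\p_tu_\ep=\Delta u_\ep-\nabla\cdot\big(\ep^{-2}Q(\ep^2u_\ep)\,K*u_\ep\big),\qquad u_\ep(0)=u_\ep^0.
\end{equation}
His small parameter is our $\ep^2$, and the standard example is $Q(s)=s/(1+s)$. We assume throughout that
\begin{equation}\label{eq:Q}
Q(s)=sq(s),\quad q\in C^\infty([0,\infty)),\quad q(0)=1,\quad q'<0\text{ on }(0,\infty),\quad Q'>0,\quad \sup Q<\infty.
\end{equation}
Solutions of \eqref{eq:sat} are global. In place of Dirac masses, they have peaks of width $\ep$ and height $\ep^{-2}$.

\subsection{Point Dynamics}
Using matched asymptotic expansions, Vel\'azquez \cite{V1} predicted that a solution with $N$ peaks converges as $\ep\to0$ to a measure
\[
\mu(t)=\rho(t)+\sum_{j=1}^NM_j(t)\delta_{x_j(t)},\qquad M_j>8\pi,
\]
which is governed by the \emph{point dynamics}
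\begin{equation}\label{eq:PD}
\begin{cases}
\p_t\rho=\Delta\rho-(K*\mu)\cdot\nabla\rho+\rho^2,& x\notin\{x_1(t),\dots,x_N(t)\},\\
\dot M_j=M_j\,\rho(t,x_j),\\
\dot x_j=\Gamma(M_j)\Big((K*\rho)(x_j)+\sum_{i\ne j}M_iK(x_j-x_i)\Big).
\end{cases}
\end{equation}
The \emph{mobility} $\Gamma$ is determined by the interior of a peak, and we write it in variational form. For each $m>8\pi$, the stationary equation $\nabla U=Q(U)K*U$ has exactly one bounded radial solution $U_m\geq0$ of mass $m$ (Lemma \ref{lem:steady}). We set
\begin{equation}\label{eq:Gamma}
\frac{m}{\Gamma(m)}=\sup_{\psi\ \mathrm{Lipschitz}}\int_{\R^2}\big(2U_m\,\p_1\psi-Q(U_m)|\nabla\psi|^2\big)dy.
\end{equation}
We will see that $0<\Gamma(m)\le\sqrt{8\pi/m}$ and that $\Gamma(m)\to1$ as $m\downarrow8\pi$.

Several rigorous results surround this prediction. Vel\'azquez proved local well-posedness of the limit system in \cite{V3}. Poupaud \cite{Pou} and Dolbeault and Schmeiser \cite{DS} regularized the kernel $K$ instead of the flux, and obtained global measure solutions with a defect measure along subsequences. Assuming that such a solution consists of a smooth part and smoothly varying atoms, the authors of \cite{DS} derived \eqref{eq:PD} with $\Gamma\equiv1$. Luckhaus, Sugiyama, and Vel\'azquez \cite{LSV} studied two other regularizations on bounded domains, one of which saturates both the flux and the production of the chemical. They showed that subsequential limits consist of a regular part and finitely many atoms, and that the limits depend on the regularization. Chen, Li, and Wang \cite{CLW} obtained a point dynamics for limits of solutions of \eqref{eq:KS} itself.

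These compactness results rest on the symmetrization of the nonlinear term used by Senba and Suzuki \cite{SS}. The regularizations in \cite{LSV} were chosen to preserve this symmetry, which the authors need in order to control the motion of mass. Equation \eqref{eq:sat} does not have it. To our knowledge, the passage from \eqref{eq:sat} to \eqref{eq:PD} has remained open, even for two peaks with no background.

\subsection{Main Result}
For a finite signed measure $\nu$, let $\|\nu\|_*$ be the supremum of $\int f\,d\nu$ over all $1$-Lipschitz functions $f$ with $|f|\le1$. Solutions of \eqref{eq:PD} are defined in Section \ref{ssec:LWP}.

\begin{thm}[Convergence to the point dynamics]\label{thm:main}
Let $Q$ satisfy \eqref{eq:Q} and let $N\ge1$. Let $0\le\rho^0\in C_c^\infty(\R^2)$, let $x_1^0,\dots,x_N^0\in\R^2$ be distinct, and let $M_1^0,\dots,M_N^0>8\pi$. Then \eqref{eq:PD} has a unique maximal solution $\mu$ on an interval $[0,T_{\max})$. If $T_{\max}<\infty$, then $\|\rho(t)\|_{L^\infty}+\sum_{i\ne j}|x_i(t)-x_j(t)|^{-1}$ is unbounded on this interval.

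Let $u_\ep$ solve \eqref{eq:sat} with $u_\ep^0=\rho^0+\sum_ju_{j,\ep}^0$, where $u_{j,\ep}^0\in C_c^\infty(\R^2)$ and, for a constant $C_0$ independent of $\ep$,
\begin{enumerate}[(i)]
\item $\int u_{j,\ep}^0\,dx=M_j^0$;
\item $\int|x-x_j^0|\,u_{j,\ep}^0\,dx\le C_0\ep$;
\item $0\le u_{j,\ep}^0\le C_0\ep^{-2}$.
\end{enumerate}
There is an exponent $\gamma>0$, depending only on the total mass, such that for every $T<T_{\max}$ and all sufficiently small $\ep$,
\begin{equation}\label{eq:main}
\sup_{0\le t\le T}\Big\|u_\ep(t)-\rho(t)-\sum_{j=1}^NM_j(t)\delta_{x_j(t)}\Big\|_*\le\ep^\gamma.
\end{equation}
\end{thm}

Theorem \ref{thm:main} confirms the prediction of \cite{V1}. The initial peaks need not be radial or close to stationary states, and the background need not be small.

\begin{remark}
If $N=2$ and $\rho^0=0$, then
\[
\frac{d}{dt}(M_1x_1+M_2x_2)=M_1M_2\big(\Gamma(M_1)-\Gamma(M_2)\big)K(x_1-x_2),
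\]
which is nonzero when $M_1$ is close to $8\pi$ and $M_2$ is large. Symmetric regularizations on $\R^2$ conserve the center of mass, so none of them produces this evolution.
\end{remark}

\begin{remark}
The theorem concerns aggregates which have already formed. We do not treat their collisions or the birth of a new aggregate; the latter is analyzed formally in \cite{V2}. We have not tried to optimize $\gamma$.
\end{remark}

\subsection{Outline of the Proof}
Our starting point is Rosenzweig's justification of the point vortex model for modified SQG equations \cite{Ros}, which builds on an argument of Marchioro \cite{Mar}. There the equation is tested with a moment of inertia localized around each limiting trajectory. The self-interaction of a vortex cancels where the weight is quadratic. The singular part of the remainder is superlinear in the mass that has escaped, and a bootstrap absorbs it.

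For \eqref{eq:sat}, the self-attraction of a peak does not vanish, but it cancels against the pressure if the peak is nearly stationary. The free energy dissipation $D$ satisfies $\int_0^TD\,dt\le C|\log\ep|$. We deduce that, outside a very small set of times, each peak is within a power of $\ep$ of a rescaled stationary state. At such times we test with a weight which is quadratic on the peak and grows like $|x|^{1/2}$ outside it. The peak contributes almost nothing. Its attraction on the surrounding mass gives a term of good sign, and the remainder is quadratic in that mass. This proves that very little mass lies just outside the peak, and it identifies the force on the peak. A corrector, the maximizer in \eqref{eq:Gamma}, converts force into velocity.

These estimates involve $D$, so they are useful only at distances below a power of $1/|\log\ep|$. At larger distances we use the same mechanism a second time, now for a moment of the deviation of $u_\ep$ from $\rho$. The result is a Gronwall inequality which closes the bootstrap.

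The argument also draws on several classical devices: concentration through the logarithmic energy, as for vortex rings \cite{BCM}; concentration-compactness \cite{L84}; the isoperimetric proof of radial symmetry \cite{L81,CK}; correctors, as in homogenization; and the relative entropy method \cite{Daf}.

\subsection{Organization of the Paper}
Section \ref{sec:pre} fixes notation and gives the basic estimates for \eqref{eq:sat}. Section \ref{sec:PD} treats the stationary states, the mobility, and the limit system. In Section \ref{sec:core} we state the bootstrap assumptions and determine the shape of the peaks. Section \ref{sec:MI} contains the moment of inertia inequality and the law of motion. We prove the Gronwall inequality in Section \ref{sec:boot} and Theorem \ref{thm:main} in Section \ref{sec:pf}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
We write $B_r=B(0,r)$ and $\jp x=(1+|x|^2)^{1/2}$. We fix a smooth radial function $0\le\chi\le1$ which equals $1$ on $B_1$ and is supported in $B_2$, and we put $\chi_r=\chi(\cdot/r)$.

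Except in Section \ref{sec:PD}, we fix a solution $\mu$ of \eqref{eq:PD} on $[0,T]$ and data as in Theorem \ref{thm:main}. We write $u=u_\ep$ and denote the total mass by $\Mt$. Constants called $C$ or $c$ depend only on $Q$, $\mu$, $T$, and $C_0$. A number $\delta>0$ will be taken small in terms of these. \emph{The constants implicit in $\lesssim$ and $O(\cdot)$ may also depend on $\delta$.} Finally, $\ep$ is small in terms of everything else, and $o(1)$ refers to $\ep\to0$. We use the scales
\begin{equation}\label{eq:scales}
\la=|\log\ep|,\qquad \ell=\ep^\theta,\qquad \ell_0=\ell^{10},\qquad L=\ell^{-20},\qquad R=L^8,
\end{equation}
where $\theta>0$ is defined by $R^{3+\Mt}=\ep^{-1/2}$.

\subsection{Potential Estimates}
Splitting the integrals at a suitable radius gives
\begin{gather}
\|K*f\|_{L^\infty}\le C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2},\label{eq:riesz}\\
\int\log_+\frac1{|x-y|}\,f(y)dy\le\la\|f\|_{L^1}+C\qquad\text{if }0\le f\le C\ep^{-2}.\label{eq:log}
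\end{gather}
Since $K$ is odd,
\begin{equation}\label{eq:sym}
\int f\,\nabla\phi\cdot K*f=-\frac1{4\pi}\iint H_\phi(x,y)f(x)f(y),\qquad H_\phi(x,y)=\frac{(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)}{|x-y|^2}.
\end{equation}
We have $|H_\phi|+|x-y||\nabla_yH_\phi|\le C\|\nabla^2\phi\|_{L^\infty}$, and therefore
\begin{equation}\label{eq:Hlip}
|H_\phi(x,y)-H_\phi(x,y')|\le C\|\nabla^2\phi\|_{L^\infty}\frac{|y-y'|}{|x-y'|}.
\end{equation}

\subsection{Free Energy and Virial Identity}
Define
\[
h(s)=\log s+\int_0^s\Big(\frac1{q(\sigma)}-1\Big)\frac{d\sigma}\sigma,\qquad P(s)=\int_0^s\frac{d\sigma}{q(\sigma)},\qquad \kappa(s)=\frac{e^{h(s)}}{Q(s)}.
\]
Then $h'=1/Q$. The inverse $F=h^{-1}$ satisfies $F'=Q(F)$, $F(v)\le e^v$, and $(P\circ F)'=F$. The function $\kappa$ is smooth and positive on $[0,\infty)$. For bounded $s$, we have $q(s)\ge c$, $0\le1-q(s)\le Cs$, and $0\le P(s)-s\le Cs^2$.

Put $q_\ep=q(\ep^2u)$ and $P_\ep=\ep^{-2}P(\ep^2u)$. Equation \eqref{eq:sat} reads $\p_tu+\nabla\cdot J=0$, where
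\begin{equation}\label{eq:J}
J=-\nabla u+q_\ep u\,K*u,\qquad\text{so that}\qquad J/q_\ep=-\nabla P_\ep+u\,K*u.
\end{equation}
With $\Theta(s)=\int_0^s(h(\sigma)-\log\sigma)d\sigma$, the free energy and its dissipation are
\[
\E(t)=\int\big(u\log u+\ep^{-2}\Theta(\ep^2u)\big)+\frac1{4\pi}\iint\log|x-y|\,u(x)u(y),\qquad D(t)=\int\frac{|J|^2}{q_\ep u}.
\]

\begin{lemma}\label{lem:basic}
The solution $u$ is global and smooth, positive for $t>0$, and of mass $\Mt$. For $t\le T$,
\[
u\le C\ep^{-2},\qquad \E(t)+\int_0^tD=\E(0),\qquad\int_0^TD\le C\la,\qquad\int|x|u\le C\sqrt\la.
\]
\end{lemma}
\begin{proof}
As long as $u$ is bounded, so is the drift. Smoothness, positivity, Gaussian decay, conservation of mass, and the energy identity are then standard. The function $U(\tau,y)=\ep^2u(\ep^2\tau,\ep y)$ solves \eqref{eq:sat} with $\ep=1$. Duhamel's formula on $[\max(0,\tau-1),\tau]$, the boundedness of $Q$, and \eqref{eq:riesz} give $\|U(\tau)\|_{L^\infty}\le C+C\sup_{\tau'\le\tau}\|U(\tau')\|_{L^\infty}^{1/2}$. Hence $U\le C$ and the solution is global. In particular, the term $\Theta$ contributes at most $C$ to $|\E|$.

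Since $\|J\|_{L^1}\le\sqrt{\Mt D}$, every Lipschitz function $\phi$ satisfies
\begin{equation}\label{eq:transport}
\Big|\int\phi\,(u(t)-u(s))\Big|\le C\|\nabla\phi\|_{L^\infty}\int_s^t\sqrt D.
\end{equation}
We have $\E(0)\le C\la$. From \eqref{eq:log} and $u\log u\ge-|x|u-e^{-|x|}$, we get $\E\ge-C\la-\int|x|u$. Taking $\phi=|x|$ in \eqref{eq:transport} yields $\int_0^TD\le C\la+C(\int_0^TD)^{1/2}$, and the last two bounds follow.
\end{proof}

By \eqref{eq:J} and \eqref{eq:sym}, we have the \emph{virial identity} and the bound
\begin{equation}\label{eq:virial}
\V(\phi):=\int\nabla\phi\cdot\frac J{q_\ep}=\int P_\ep\Delta\phi-\frac1{4\pi}\iint H_\phi\,u(x)u(y),\qquad|\V(\phi)|\le C\sqrt D\Big(\int|\nabla\phi|^2u\Big)^{1/2}.
\end{equation}
The next lemma identifies the leading part of the energy in terms of $W(t)=\frac1{4\pi}\sum_jM_j(t)(M_j(t)-8\pi)$.

\begin{lemma}\label{lem:upper}
Suppose that $u(t)=\sum_ju_j+f_1+f_2$ at some time $t\le T$, where $u_j\ge0$, $\sum_ju_j\le u(t)$, and for some points $p_j$,
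\[
\int u_j=M_j(t)+o(1),\qquad\int|x-p_j|u_j\lesssim\ep,\qquad\|f_1\|_{L^1}=o(1),\qquad\|f_2\|_{L^\infty}\le C.
\]
Then $\E(t)\le-\la W(t)+o(\la)$.
\end{lemma}
\begin{proof}
Since $\log_+u\le\min(2\la+C,u)$, the entropy is at most $2\la\sum_jM_j+o(\la)$. Pairs with $|x-y|\geq1$ contribute $O(\sqrt\la)$ to the interaction energy. For the other pairs we use $u\otimes u\ge\sum_ju_j\otimes u_j$. Jensen's inequality gives $\iint\log|x-y|\,u_j(x)u_j(y)\le-\la M_j^2+o(\la)$, and the lemma follows.
\end{proof}

\section{Point Dynamics}\label{sec:PD}
\subsection{Stationary States}
In the next two lemmas, constants are uniform for $m$ in compact subsets of $(8\pi,\infty)$.

\begin{lemma}\label{lem:steady}
There is a family of radially decreasing functions $U_m=F(v_m)$ of mass $m\in(8\pi,\infty)$, with $\nabla v_m=K*U_m$, which has the following properties.
\begin{enumerate}[(i)]
\item The map $m\mapsto v_m(0)$ is a $C^1$ diffeomorphism onto $\R$, the map $m\mapsto U_m\in L^1$ is $C^1$, and
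\[
U_m\le C\jp y^{-4},\qquad|\nabla v_m|\le C\jp y^{-1},\qquad|\p_mv_m|\le C\log(2+|y|),\qquad\int Q(U_m)\le\sqrt{8\pi m}.
\]
\item Every nonzero solution $0\le U\in L^1\cap L^\infty$ of $\nabla U=Q(U)K*U$ is a translate of some $U_m$. Moreover, $\int P(U_m)=m^2/8\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $v$ be the radial solution of $-\Delta v=F(v)$ with $v(0)=\alpha$, and let $U=F(v)$. Write a dot for $r\p_r$, and put $a=-\dot v$, $z=r^2U$, and $q=q(U)$. Then
\[
\dot a=z,\qquad\dot z=(2-qa)z,\qquad\text{hence}\qquad z=2a-\int_0^aq\,a'\,da',
\]
where $q$ is viewed as a function of the increasing variable $a$. Since $z>0$, we have $a\le4/q(F(\alpha))$. Thus $a$ has a limit $a_\infty$, and the limit of $z=\dot a$ must be zero. So $\int_0^{a_\infty}qa\,da=2a_\infty$, and $q<1$ forces $a_\infty>4$. The mass of $U$ is $m=2\pi a_\infty$. Furthermore, $(\int q\,da)^2\le2\int qa\,da=4a_\infty$, which is the bound on $\int Q(U)$. Since $a>4$ for large $r$, we have $U\le C\jp y^{-4}$ and $|\nabla v|\le C\jp y^{-1}$, locally uniformly in $\alpha$.

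Let $\psi=\p_\alpha v$ and $n=\p_\alpha a$. Then $\dot\psi=-n$ and $\dot n=qz\psi$, so $|\psi|\le C\log(2+r)$ by Gronwall's inequality. Hence $U\in L^1$ is a $C^1$ function of $\alpha$, and $dm/d\alpha=2\pi n(\infty)$. The functions $Y_1=z\psi+an$ and $Y_2=qY_1-2n$ satisfy
\[
\dot Y_1=(2-qa)Y_1+aY_2,\qquad\dot Y_2=\dot q\,Y_1.
\]
Here $\dot q>0$, $Y_1>0$ for small $r>0$, and $Y_2(0)=0$. Therefore both functions stay positive and $Y_2$ increases. Its limit is $(a_\infty-2)n(\infty)$, so $dm/d\alpha>0$.

As $\alpha\to-\infty$, the upper bound on $a$ gives $m\to8\pi$. By \eqref{eq:riesz}, $|\nabla U|\le C(mU(0))^{1/2}$ with $C$ depending only on $Q$. Integrating $U$ near the origin then gives $U(0)\le Cm$, so $m\to\infty$ as $\alpha\to\infty$.

(ii) We have $|\nabla U|\le CU$, so $U$ is positive and Lipschitz, and it tends to zero at infinity. The function $v=h(U)$ satisfies $\nabla v=K*U$ and $-\Delta v=F(v)$, so it is smooth. Let $m=\int U$. Testing $\nabla P(U)=U\,K*U$ with $\nabla(|y|^2\chi_r)$ and letting $r\to\infty$ gives $\int P(U)=m^2/8\pi$.

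We now follow \cite{L81,CK}. Let $g(s)=\int_{\{v>s\}}U$. The critical set of $v$ is null because $\Delta v<0$, so $g$ is absolutely continuous. For a.e.\ $s$, we have $g=\int_{\{v=s\}}|\nabla v|$ and $-g'=F(s)\int_{\{v=s\}}|\nabla v|^{-1}$. The Cauchy--Schwarz and isoperimetric inequalities give
\[
\frac{m^2}2=-\int gg'\,ds\ge4\pi\int F(s)\,|\{v>s\}|\,ds=4\pi\int P(U)=\frac{m^2}2.
\]
Hence almost every nonempty set $\{v>s\}$ is a disc. By \cite{GNN}, a positive $C^2$ solution of $-\Delta w=f(w)$ in a disc, with $f\in C^1$ and zero boundary values, is radial and strictly decreasing. We apply this to $v-s$ and let $s\to-\infty$.
\end{proof}

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
If $\Delta\varphi+Q(U_m)\varphi=0$ on $\R^2$, $|\nabla\varphi|\le C\jp y^{-1}$, $\varphi(0)=0$, and $\nabla\varphi(0)=0$, then $\varphi=0$.
\end{lemma}
\begin{proof}
An angular Fourier coefficient of order $k$ is a multiple of the solution $f\sim r^k$ of $f''+f'/r-k^2f/r^2+Q(U_m)f=0$. The conditions at the origin remove $k=0,1$. The positive function $Z=-v_m'$ solves the equation with $k=1$, and $rZ\to m/2\pi$. For $k\ge2$, we have $(rZ^2(f/Z)')'=(k^2-1)fZ/r$. So $f$ stays positive and $rZ^2(f/Z)'\ge c$ for $r\ge1$. This gives $f\ge cr$ for large $r$, whereas $\varphi$ grows at most logarithmically.
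\end{proof}

\subsection{Mobility}
\begin{lemma}[Corrector]\label{lem:corr}
There are functions $\Psi^i_m(y)=f_m(|y|)y_i/|y|$ and $\Sigma^i_m$, for $i=1,2$, such that
\begin{gather}
Q(U_m)\nabla\Psi_m^i-U_me_i=\nabla^\perp\Sigma_m^i,\qquad\int U_m\nabla\Psi_m^i=\frac m{\Gamma(m)}e_i,\label{eq:corr}\\
|\nabla\Psi_m^i|+|\nabla^2\Psi_m^i|\le C,\qquad|\Sigma_m^i|\le C|y|U_m,\notag
\end{gather}
locally uniformly in $m$. The function $\Gamma$ is locally Lipschitz, and $q(U_m(0))\le\Gamma(m)\le\sqrt{8\pi/m}$.
\end{lemma}
\begin{proof}
We drop the index $m$. Solve $\nabla\cdot(Q(U)\nabla\Psi^1)=\p_1U$ in $B_n$ with zero boundary values. By symmetry, $\Psi^1=f(|y|)y_1/|y|$. On the half-disc $\{y_1>0\}$, we have $\p_1U<0$ and $\nabla\cdot(Q(U)\nabla y_1)=Q'(U)\p_1U$. The maximum principle gives $0\le\Psi^1\le y_1/\inf Q'(U)$ there. Letting $n\to\infty$ along a subsequence, we obtain a solution on $\R^2$ with $|\Psi^1|\le C|y|$. Its equation can be written as $\Delta\Psi^1+Q'(U)\nabla v\cdot\nabla\Psi^1=\p_1v$. Interior estimates on $B(y,\jp y/2)$ bound $\nabla\Psi^1$, and Schauder estimates on unit balls then bound $\nabla^2\Psi^1$.

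With $\nabla^\perp=(-\p_2,\p_1)$, the divergence-free field $Q(U)\nabla\Psi^1-Ue_1$ has the stream function $\Sigma^1=(U-Q(U)f')y_2$. For Lipschitz $\psi$, the decay of $U$ gives $\int Q(U)\nabla\Psi^1\cdot\nabla\psi=\int U\p_1\psi$. So $\Psi^1$ is a maximizer in \eqref{eq:Gamma}, and the maximum equals $\int U\p_1\Psi^1$. Also $\int U\p_2\Psi^1=0$ by symmetry. The case $i=2$ follows by rotation.

The supremum in \eqref{eq:Gamma} may thus be restricted to $|\nabla\psi|\le C$, so it is locally Lipschitz in $m$. Maximizing the integrand pointwise bounds it above by $m/q(U(0))$. Taking $\psi$ linear bounds it below by $m^2/\int Q(U)$.
\end{proof}

\subsection{Local Well-Posedness}\label{ssec:LWP}
For completeness, we construct solutions in the class that we need; compare \cite{V3}.

\begin{mydef}\label{def:sol}
A \emph{solution of \eqref{eq:PD} on $[0,T]$} is a weakly continuous family $\mu=\rho+\sum_jM_j\delta_{x_j}$ with the following properties. The density $\rho\ge0$ is bounded in $L^1\cap L^\infty$. The masses $M_j>8\pi$ and the distinct points $x_j$ are Lipschitz in time, and the equation for $\dot x_j$ holds a.e. Finally,
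\begin{equation}\label{eq:weak}
\frac d{dt}\int\phi\,d\mu=\int\big(\p_t\phi+\Delta\phi+\nabla\phi\cdot K*\mu\big)d\mu
\end{equation}
for all $\phi\in C_c^\infty([0,T]\times\R^2)$ such that $\nabla\phi=0$ near the curves $x=x_j(t)$.
\end{mydef}

\begin{prop}\label{prop:LWP}
For $0\le\rho^0\in L^1\cap L^\infty$, a solution exists for a time which depends only on $\|\rho^0\|_{L^\infty}$, the total mass, and the initial separation of the points. Every solution conserves mass, has a density $\rho$ which is continuous for $t>0$, and satisfies \eqref{eq:PD}. If $\rho^0\in C_c^\infty$, then on $[0,T]$
\begin{equation}\label{eq:rho}
\rho+\min\big(1,\min_j|x-x_j(t)|\big)|\nabla\rho|\le Ce^{-|x|},
\end{equation}
and $\nabla^2\rho$ is bounded on compact sets disjoint from the curves.
\end{prop}
\begin{proof}
Let $\varphi_n$ be radial mollifiers. In the first equation of \eqref{eq:PD}, replace $\delta_{x_j}$ by $\varphi_n(\cdot-x_j)$, and in the other two, replace $\rho$ by $\varphi_n*\rho$. This system is locally solvable by contraction. It conserves $\int\rho+\sum_jM_j$, the masses $M_j$ are nondecreasing, and the maximum principle gives $0\le\rho\le\|\rho^0\|_{L^\infty}/(1-t\|\rho^0\|_{L^\infty})$. So $M_j$ and $x_j$ are uniformly Lipschitz for a time of the stated kind. Away from the curves the drift is bounded, and interior parabolic estimates \cite{Lie} give compactness. For a given $\phi$, identity \eqref{eq:weak} holds for large $n$, and it passes to the limit.

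Now consider any solution. Conservation of mass follows from \eqref{eq:weak}. Off the curves, $\rho$ solves the first equation of \eqref{eq:PD}, with $|K*\mu|\le C/s$, where $s=\min(1,\min_j|x-x_j|)$. If $\rho^0\in C_c^\infty$, comparison with $Ce^{Ct-|x|}$ outside a large ball gives the decay of $\rho$. Local $W^{2,p}$ estimates on cylinders of radius $cs$ then give \eqref{eq:rho}, and Schauder estimates bound $\nabla^2\rho$.

It remains to prove continuity on the curves. Pass to the frame of $x_j$, and rescale a backward cylinder of small radius $s$ around the curve to $(-1,0]\times B_1$. For $x\ne0$,
\[
\p_t\rho-\Delta\rho-\Big(\frac{M_j}{2\pi}\frac x{|x|^2}+O(s)\Big)\cdot\nabla\rho=O(s^2).
\]
Since $|x|^{-1}$ is a supersolution, the maximum principle holds for bounded functions on the punctured cylinder. Let $A$ be the oscillation of $\rho$ there. By Harnack's inequality, one of $\rho-\inf\rho$ and $\sup\rho-\rho$ is at least $cA-Cs^2$ on $[-\frac12,0]\times\p B_{1/2}$. Comparison with the subsolution $|x|^2+t+\frac14$ extends this bound, with a smaller $c$, to the cylinder of radius $\frac14$. The oscillation therefore decays geometrically, and $\rho$ is continuous. Testing \eqref{eq:weak} with $\chi_s(x-x_j(t))$, letting $s\to0$, and using $\int K\cdot\nabla\chi_s=1$, we obtain $\dot M_j=M_j\rho(t,x_j)$.
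\end{proof}

Uniqueness will follow from \eqref{eq:main}, which we prove for every solution.

\section{Structure of the Aggregates}\label{sec:core}
\subsection{Setup}
Let $T_*$ be the largest time in $[0,T]$ such that
\begin{equation}\label{eq:boot}
\|u(t)-\mu(t)\|_*\le\la^{-3}\qquad\text{and}\qquad\E(t)\le-\la W(t)+\delta\la\qquad\text{for }0\le t\le T_*.
\end{equation}
Both inequalities are strict at $t=0$, by the hypotheses and Lemma \ref{lem:upper}. Until Section \ref{sec:pf}, all times lie in $[0,T_*]$. Since $\rho$ is bounded, the first inequality implies
\begin{equation}\label{eq:mass}
\int_{B(x_j,4\delta)}u\le M_j+\delta,\qquad\int_{B(x,4\delta)\setminus\bigcup_jB(x_j,\la^{-2})}u\le\delta\quad\text{for all }x\in\R^2.
\end{equation}

\begin{lemma}[Concentration]\label{lem:conc}
For each $t$ and $j$, there is a point $p\in B(x_j,2\la^{-2})$ with $\int_{B(p,\sqrt\ep)}u\ge M_j-C\delta$.
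\end{lemma}
\begin{proof}
Let $u_j=u1_{B(x_j,\delta)}$, let $u_0=u-\sum_ju_j$, and let $\Lambda_j=\max_x\int\log_+|x-y|^{-1}u_j(y)dy$. By \eqref{eq:log} and \eqref{eq:mass}, $\Lambda_0\le2\delta\la$, and $\Lambda_j\le(M_j+2\delta)\la$ for $j\ge1$. The inequality $ab\le a\log a+e^b$ gives $\int u_j\log u_j\ge(2-\delta)\Lambda_j-O(1)$ for $j\ge1$, and $\int u_0\log u_0\ge-C\sqrt\la$. Hence
\[
\E\ge-\frac1{4\pi}\sum_{j\geq1}(M_j-8\pi)\Lambda_j-C\delta\la.
\]
By \eqref{eq:boot}, $\sum_j(M_j-8\pi)(M_j\la-\Lambda_j)\le C\delta\la$. Each factor $M_j\la-\Lambda_j$ is at least $-2\delta\la$, so $\Lambda_j\ge(M_j-C\delta)\la$. At a point $p$ where the maximum is attained,
\[
\Lambda_j\le\frac\la2(M_j+\delta)+\frac\la2\int_{B(p,\sqrt\ep)}u+C.
\]
This gives the lower bound on the mass, and \eqref{eq:mass} locates $p$.
\end{proof}

\subsection{Profile of an Aggregate}
Call a time $t>0$ \emph{good} if $D(t)\le L^4$. Given a center $b$, we use the inner variables $U(y)=\ep^2u(t,b+\ep y)$ and $\mathcal J(y)=\ep^3J(t,b+\ep y)$. They satisfy
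\begin{equation}\label{eq:inner}
\nabla U=Q(U)K*U-\mathcal J,\qquad\int\frac{|\mathcal J|^2}{Q(U)}=\ep^2D,\qquad U+|K*U|\le C.
\end{equation}

\begin{prop}\label{prop:profile}
For each good time and each $j$, there are a center $b\in B(x_j,3\la^{-2})$, a mass $m$ with $|m-M_j|\le C\delta$, and a function $v$ with $\nabla v=K*U$, such that
\[
\|U-U_m\|_{L^1(B_R)}\lesssim\frac1R,\qquad|v(y)-v_m(y)|\lesssim\frac{|y|}R\quad\text{on }B_R.
\]
\end{prop}
\begin{proof}
It suffices to show that every sequence of good times, with $\ep\to0$, has a subsequence along which these bounds hold uniformly. We pass to subsequences freely and assume that $M_j\to M$.

\emph{Step 1: a single profile carries almost all the mass.} By \eqref{eq:inner}, $\int|\nabla U|^2/U\le C$. Hence, for any choice of centers, $U$ converges in $L^2_{loc}$ along a subsequence. The fields $K*U$ converge locally uniformly to the field of the limit, because mass at distance $r$ contributes at most $C/r$. By Lemma \ref{lem:steady}, the limit is either zero or a translate of some $U_m$.

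Let $p$ be as in Lemma \ref{lem:conc}. Select successively sequences of centers in $B(p,2\sqrt\ep)$ which have nonzero limits and whose mutual distances, divided by $\ep$, tend to infinity. The masses of the limits satisfy $m_i>8\pi$ and $\sum_im_i\le M+\delta$, so the selection terminates. In inner variables, consider the unit squares which meet the image of $B(p,\sqrt\ep)$ and lie at distance at least $r$ from all centers. Their masses tend to zero uniformly as $\ep\to0$ and then $r\to\infty$, since otherwise we could select another center. On each unit square, the Sobolev inequality gives $\int U^2\le C\int U\cdot\int(U+|\nabla U|^2/U)$. Summing over the squares and using $P(U)-U\le CU^2$, we find
\[
\limsup\int_{B(p,\sqrt\ep)}(P_\ep-u)\le\sum_i\Big(\frac{m_i^2}{8\pi}-m_i\Big).
\]
Now apply \eqref{eq:virial} to $\phi=|x-p|^2\chi_{\sqrt\ep}(x-p)$. We have $|\V(\phi)|\le C\sqrt{\ep D}\to0$, and the set $B(x_j,4\delta)\setminus B(p,\sqrt\ep)$ has mass at most $C\delta$. Hence $4\int_{B(p,\sqrt\ep)}P_\ep\ge M^2/2\pi-C\delta$. Therefore $\sum_im_i(m_i-8\pi)\ge M(M-8\pi)-C\delta$, and the largest mass $m_\infty$ is at least $M-C\delta$.

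The limiting potential $v_{m_\infty}$ has a strict maximum. So we can choose $b$ such that $U\to U_{m_\infty}$ in $L^2_{loc}$ and $(K*U)(0)=0$.

\emph{Step 2: $U$ is nearly a function of its potential.} Let
\[
\tilde v(y)=\frac1{2\pi}\int\log\frac{|y'|}{|y-y'|}\,U(y')dy'.
\]
The kernel is at most $\log(1+|y|)+\log_+|y-y'|^{-1}$, and it has a similar lower bound. Thus $|\tilde v|\le\frac\Mt{2\pi}\log(1+|y|)+C$. A fixed ball contains mass at least $M-C\delta$, and the rest of $B_{\delta/\ep}$ contains at most $C\delta$. The mass outside $B_{\delta/\ep}$ contributes at most $C$ to $\tilde v$ on $B_{2R}$. For small $\delta$, it follows that
\begin{equation}\label{eq:tail}
\tilde v(y)\le-\frac{M-C\delta}{2\pi}\log\jp y+O(1)\le-4\log\jp y+O(1)\qquad\text{on }B_{2R}.
\end{equation}
The function $z=e^{(h(U)-\tilde v)/2}$ satisfies $4e^{\tilde v}|\nabla z|^2=\kappa(U)|\mathcal J|^2/Q(U)$. Let $\bar z$ be its mean over $B_{2R}$. Poincar\'e's inequality and \eqref{eq:scales} give
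\[
\|z-\bar z\|_{L^2(B_{2R})}\le CR^{1+\Mt/4\pi}\ep L^2\le C\sqrt\ep.
\]
Restricting to $B_1$ shows that $2\log\bar z\to v_{m_\infty}(0)$. Set $v=\tilde v+2\log\bar z$. Then $e^{h(U)/2}-e^{v/2}=e^{\tilde v/2}(z-\bar z)$, and $s\mapsto F(2\log s)$ is Lipschitz on bounded sets. By \eqref{eq:tail},
\begin{equation}\label{eq:UF}
\|U-F(v)\|_{L^1(B_{2R})}\lesssim R\sqrt\ep\le R^{-2},\qquad F(v)\lesssim\jp y^{-4}\quad\text{on }B_{2R}.
\end{equation}

\emph{Step 3: the rate.} Define $m$ by $v_m(0)=v(0)$, so that $m\to m_\infty$. The function $\varphi=v-v_m$ and its gradient vanish at the origin, and $\nabla\varphi=K*(U-U_m)$. By \eqref{eq:UF} and \eqref{eq:riesz},
\begin{equation}\label{eq:fixed}
\nabla\varphi=K*\big((F(v)-F(v_m))1_{B_R}\big)+O(1/R)\qquad\text{on }B_R.
\end{equation}
Let $\Lambda=\sup_{B_R}|\nabla\varphi|$. Then $|F(v)-F(v_m)|\lesssim\Lambda\jp y^{-3}$ on $B_R$.

Suppose that $R\Lambda\to\infty$. Then $\varphi/\Lambda$ converges locally uniformly to a function $\varphi_\infty$, and the density in \eqref{eq:fixed}, divided by $\Lambda$, converges in $L^1\cap L^\infty$ to $Q(U_{m_\infty})\varphi_\infty$. By \eqref{eq:riesz} and \eqref{eq:fixed},
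\[
\nabla\varphi_\infty=K*\big(Q(U_{m_\infty})\varphi_\infty\big)=O(\jp y^{-1}),\qquad\sup_{B_R}|\nabla\varphi/\Lambda-\nabla\varphi_\infty|\to0.
\]
Thus $\varphi_\infty$ is nonzero and vanishes at the origin together with its gradient. This contradicts Lemma \ref{lem:nondeg}. Hence $\Lambda\lesssim1/R$, and both estimates follow.
\end{proof}

\subsection{Freezing the Parameters}
We make the parameters piecewise constant in time, which spares us from differentiating them. Fix $b,m,v$ for each good time and each $j$. Put $t_0=0$, and let $t_{k+1}$ be the first good time in $[t_k+\ep L^{-4},T_*]$, as long as there is one. This is well defined because $D$ is lower semicontinuous. Let $t_n$ be the last such time, so that $n\le TL^4/\ep$, and put $t_{n+1}=T_*$. Set
\[
I_k=[t_k,t_{k+1}),\qquad\sigma_k=\int_{I_k}(1+\sqrt D).
\]
Call $I_k$ \emph{regular} if $1\le k<n$ and $\sigma_k\le4\ep L^{-2}$. Let $\Tc$ be the set of good times which lie in regular intervals.

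The times which are not good contribute at most $C\la L^{-2}$ to $\int(1+\sqrt D)$. The good times contribute at most $2\ep L^{-2}$ to each $\sigma_k$, which is at most half of $\sigma_k$ if $\sigma_k>4\ep L^{-2}$. Therefore
\begin{equation}\label{eq:bad}
\int_{[0,T_*]\setminus\Tc}(1+\sqrt D)\le C\la L^{-2}.
\end{equation}
For $t\in I_k$ with $k\ge1$, we denote by $b_j=b_j^k$ and $m_j=m_j^k$ the parameters at time $t_k$.

\begin{lemma}\label{lem:freeze}
We have $|b_j^1-x_j^0|\lesssim\sigma_0+\ep$. If $k\ge1$ and $b,m$ are the parameters at a good time $t\in\overline{I_k}$, then
\begin{equation}\label{eq:par}
|b-b_j^k|+\ep|m-m_j^k|\lesssim\sigma_k+\ep/R.
\end{equation}
Consequently, for $t\in\Tc$, in the inner variables centered at $b_j$, there is a function $v$ with $\nabla v=K*U$ and
\begin{equation}\label{eq:frozen}
\|U-U_{m_j}\|_{L^1(B_{2L})}\lesssim L^{-2},\qquad\|v-v_{m_j}\|_{L^\infty(B_{2L})}\lesssim L^{-1}.
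\end{equation}
\end{lemma}
\begin{proof}
Let $r=|b-b_j^k|/2$, which is $o(1)$ by Proposition \ref{prop:profile} and \eqref{eq:bad}. Suppose first that $r\ge A\ep$ for a large $A=O(1)$, and take $\phi=(r-|x-b_j^k|)_+$. Proposition \ref{prop:profile} and \eqref{eq:mass} give $\int\phi\,u(t_k)\ge2r$ and $\int\phi\,u(t)\le r$. So $r\le C\sigma_k$ by \eqref{eq:transport}, and \eqref{eq:par} follows. The same argument, using hypotheses (i) and (ii) at time zero, bounds $|b_j^1-x_j^0|$.

Suppose now that $r<A\ep$, and let $p=(b-b_j^k)/\ep$. For every $1$-Lipschitz $\psi$ supported in $B_{4A}$, \eqref{eq:transport} gives
\[
\Big|\int\psi\,\big(U_m(\cdot-p)-U_{m_j^k}\big)\Big|\lesssim\frac{\sigma_k}\ep+\frac1R.
\]
Consider the $C^1$ map $(p,m)\mapsto U_m(\cdot-p)$ into the dual of this space of test functions. It is injective, because the location and the value of the maximum determine $(p,m)$. Its differential is injective, because $\p_mU_m$ is radial and nonzero while $\p_1U_m,\p_2U_m$ have angular order one. It is therefore bi-Lipschitz on our compact set of parameters, and \eqref{eq:par} follows.

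On a regular interval, $|p|+|m-m_j^k|\lesssim L^{-2}$. With Lemma \ref{lem:steady}(i), this gives \eqref{eq:frozen}.
\end{proof}

\section{Moment of Inertia Inequality and Law of Motion}\label{sec:MI}
\subsection{Setup}
For $t\in\Tc$, define the cores, the exterior density, and a coarse version of $u$ by
\[
\Cc_j=B(b_j,\ep L),\qquad u^\sharp=u1_{\R^2\setminus\bigcup_j\Cc_j},\qquad\nu=u^\sharp+\sum_jm_j\delta_{b_j}.
\]
By \eqref{eq:frozen} and \eqref{eq:mass}, for every $x\in\R^2$,
\begin{equation}\label{eq:halo}
\int_{\Cc_j}u=m_j+O(L^{-2}),\qquad\int_{\Cc_j}|y-b_j|u(y)dy\lesssim\ep,\qquad\int_{B(x,2\delta)\setminus\bigcup_jB(b_j,\ep L/2)}u\le C\delta.
\end{equation}
We also define the external field and an approximate trajectory by
\[
A_j(t)=\int_{|y-b_j|>2\ell_0}K(b_j-y)\,d\nu(y),\qquad X_j(t)=x_j^0+\int_{\Tc\cap[0,t]}\Gamma(m_j)A_j\,ds.
\]
This section proves the following two propositions.

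\begin{prop}[Moment of inertia inequality]\label{prop:MI}
For $t\in\Tc$,
\[
\mathcal I_j:=\int_{B(b_j,\delta)}\frac{u^\sharp(x)\,dx}{(|x-b_j|^2+\ell_0^2)^{3/4}}\lesssim1+D.
\]
In particular, $\int_{B(b_j,s)}u^\sharp\lesssim s^{3/2}(1+D)$ for $\ell_0\le s\le\delta$.
\end{prop}

\begin{prop}[Law of motion]\label{prop:motion}
For $t\in\Tc$, we have $|b_j-X_j(t)|\lesssim\la\ell^5$. In particular, $\Cc_j\subset B(X_j(t),\ell^4)$.
\end{prop}

\subsection{Cancellation of the Self-Interaction}
\begin{lemma}\label{lem:cancel}
For $t\in\Tc$, we have $\ep^2\int(u^\sharp)^2\lesssim L^{-1}$, and for $\phi\in C_c^3(\R^2)$,
\begin{equation}\label{eq:cancel}
\V(\phi)=\int u^\sharp\Delta\phi-\frac1{4\pi}\iint_{x\ne y}H_\phi\,d\nu\,d\nu+O\big(L^{-1}\|\nabla^2\phi\|_{L^\infty}+\ep L\|\nabla^3\phi\|_{L^\infty}\big).
\end{equation}
\end{lemma}
\begin{proof}
Take smooth functions $0\le\zeta\le1$ whose supports have diameter at most $\delta$, have bounded overlap, and avoid the balls $B(b_j,\ep L/2)$, and whose squares sum to $1$ outside the cores. In inner variables, we may arrange that $|\nabla\zeta|\lesssim1/L$. Multiply \eqref{eq:inner} by $\zeta^2\nabla U/Q(U)$ and integrate by parts. Since $\nabla\cdot K*U=-U$ and $Q(U)\le U$, we get
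\[
\int\zeta^2\frac{|\nabla U|^2}U\le2\int\zeta^2U^2+\int\zeta^2\frac{|\mathcal J|^2}{Q(U)}+O(L^{-1})\int_{\operatorname{supp}\zeta}U.
\]
On the other hand, the Sobolev inequality and \eqref{eq:halo} give
\[
\int\zeta^2U^2\le\Big(\int|\nabla(\zeta U)|\Big)^2\le C\delta\int\zeta^2\frac{|\nabla U|^2}U+O(L^{-2})\int_{\operatorname{supp}\zeta}U.
\]
We combine the two inequalities, absorb $\int\zeta^2U^2$, and sum over $\zeta$. This proves the first claim. It allows us to replace $P_\ep$ by $u$ outside the cores in \eqref{eq:virial}.

Within a core, we replace $\nabla^2\phi$ by $\nabla^2\phi(b_j)$ and $U1_{B_L}$ by $U_{m_j}$, with an admissible error. Since $U_{m_j}$ is radial, the pressure and the self-interaction of the core then add up to
\[
\Delta\phi(b_j)\Big(\int P(U_{m_j})-\frac{m_j^2}{8\pi}\Big)=0.
\]
For pairs with $y\in\Cc_j$ and $x\notin\Cc_j$, we may replace $u(y)dy$ by $m_j\delta_{b_j}$, using \eqref{eq:Hlip}, \eqref{eq:halo}, and $|x-b_j|\ge\ep L$.
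\end{proof}

\subsection{Proof of Proposition \ref{prop:MI}}
Let $s(x)=(|x-b_j|^2+\ell_0^2)^{1/2}$ and $\phi=s^{1/2}\chi_\delta(\cdot-b_j)$. The error in \eqref{eq:cancel} is $O(1)$. For $x\in B(b_j,\delta)$, we have $\Delta\phi\le s^{-3/2}$ and $H_\phi(x,b_j)=\frac12s^{-3/2}$. Since $m_j>8\pi$, diffusion and the attraction of the core together contribute
\[
\int_{B(b_j,\delta)}\Big(\Delta\phi-\frac{m_j}{2\pi}H_\phi(x,b_j)\Big)u^\sharp\le-\mathcal I_j.
\]
For $x,y\in B(b_j,\delta)$, we have $|H_\phi(x,y)|\le C(s(x)^{-3/2}+s(y)^{-3/2})$. To see this, use the Hessian of $\phi$ if $|x-y|\le\frac12\max(s(x),s(y))$, and its gradient otherwise. By \eqref{eq:halo}, the term quadratic in $u^\sharp1_{B(b_j,\delta)}$ is therefore at most $C\delta\mathcal I_j\le\frac12\mathcal I_j$.

If $y\notin B(b_j,\delta)$, then $|H_\phi(x,y)|\lesssim1+|\nabla\phi(x)|$. Since $\nabla\phi(b_j)=0$, H\"older's inequality shows that the remaining terms are $O(1+\mathcal I_j^{1/3})$. Finally, $|\nabla\phi|\le1$ on $\Cc_j$, so $\int|\nabla\phi|^2u\lesssim1+\mathcal I_j^{2/3}$. The bound in \eqref{eq:virial} now gives
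\[
\mathcal I_j\lesssim(1+\sqrt D)(1+\mathcal I_j^{1/3}),
\]
and the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:motion}}
Fix $j$, a regular interval $I_k$, and a coordinate $i$. Write $m=m_j^k$, $b=b_j^k$, and $y=(x-b)/\ep$. We test the equation with $\phi(x)=\ep(\chi_L\Psi^i_m)(y)$, whose gradient is bounded:
\begin{equation}\label{eq:step}
\int\phi\,\big(u(t_{k+1})-u(t_k)\big)=\int_{I_k}\int\nabla\phi\cdot J.
\end{equation}

\subsubsection{Estimate for the Displacement}
Let $p=(b_j^{k+1}-b)/\ep$ and $m'=m_j^{k+1}$, so that $|p|+|m'-m|\lesssim L^{-2}$. The function $\chi_L\Psi_m^i$ is odd, so it has zero integral against $U_m$ and $U_{m'}$. By Proposition \ref{prop:profile}, Taylor's formula, and \eqref{eq:corr}, the left side of \eqref{eq:step} equals
\begin{equation}\label{eq:lhs}
\ep\int(\chi_L\Psi_m^i)(y+p)U_{m'}(y)dy+O\Big(\frac{\ep L}R\Big)=\frac m{\Gamma(m)}\ep p_i+O\big(L^{-2}\ep|p|+\ep L^{-7}\big).
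\end{equation}

\subsubsection{Estimate for the Flux}
Let $t\in I_k\cap\Tc$, and let $v$ be as in \eqref{eq:frozen}. By \eqref{eq:inner}, $\kappa(U)e^{-v}\mathcal J=-\nabla e^{h(U)-v}$ is a gradient, so it is orthogonal to $\nabla^\perp(\chi_L\Sigma_m^i)$. Hence
\[
\int\Big(\nabla\phi-\frac{\chi_L(y)}{q_\ep}e_i\Big)\cdot J\,dx=\int Y\cdot J\,dx,\qquad Y=\nabla(\chi_L\Psi_m^i)-\frac{\chi_L}{q(U)}e_i-\kappa(U)e^{-v}\nabla^\perp(\chi_L\Sigma_m^i).
\]
By Lemma \ref{lem:corr}, $|\nabla^\perp(\chi_L\Sigma_m^i)|\le Ce^{v_m}$, so $Y$ is bounded. On $B_L$, identity \eqref{eq:corr} says that $Y$ vanishes if $(U,v)$ is replaced by $(U_m,v_m)$. Thus $|Y|\lesssim|U-U_m|+|v-v_m|$ there. Since $\int_{B_{2L}\setminus B_L}U\lesssim L^{-2}$, we get $\int|Y|^2U\lesssim L^{-2}$. By Cauchy--Schwarz,
\begin{equation}\label{eq:flux}
\int\nabla\phi\cdot J=\int\chi_L(y)\frac{J_i}{q_\ep}+O(L^{-1}\sqrt D).
\end{equation}

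\subsubsection{Estimate for the Force}
Let $\tilde\phi=(x-b)_i\chi_{\ell_0}(x-b)$. The field $\nabla\tilde\phi-\chi_L(y)e_i$ is bounded, and it vanishes on $\Cc_j$ and outside $B(b,2\ell_0)$. By Proposition \ref{prop:MI}, the integral on the right of \eqref{eq:flux} equals $\V(\tilde\phi)+O(\ell_0^{3/4}(1+D))$.

We evaluate $\V(\tilde\phi)$ by \eqref{eq:cancel}. Since $|\nabla^2\tilde\phi|\le C/\ell_0$, the error and all terms involving $u^\sharp1_{B(b,2\ell_0)}$ are $O(\ell_0^{1/2}(1+D))$. The only other term is the interaction of $m\delta_b$ with the mass outside $B(b,2\ell_0)$, which equals $m(A_j)_i$. Therefore
\begin{equation}\label{eq:force}
\int\nabla\phi\cdot J=m(A_j)_i+O\big(\ell^5(1+D)\big),\qquad t\in I_k\cap\Tc.
\end{equation}

\subsubsection{Conclusion of Proof}
On $I_k\setminus\Tc$ we use $|\int\nabla\phi\cdot J|\le C\sqrt D$. From \eqref{eq:step}, \eqref{eq:lhs}, \eqref{eq:force}, and \eqref{eq:par}, we obtain
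\[
\big|b_j^{k+1}-b_j^k-X_j(t_{k+1})+X_j(t_k)\big|\lesssim\ell^5\int_{I_k}(1+D)+\int_{I_k\setminus\Tc}\sqrt D+\ep L^{-7}.
\]
On an interval which is not regular, $X_j$ is constant, and Lemma \ref{lem:freeze} bounds the increment of $b_j$. We sum over at most $TL^4/\ep$ intervals and use \eqref{eq:bad} to find $|b_j^k-X_j(t_k)|\lesssim\la\ell^5$ for $1\le k\le n$. Since $|A_j|\le C/\ell_0$, the curve $X_j$ moves by at most $\ep$ on each $I_k$. \qed

\section{Bootstrapped Moment Estimate}\label{sec:boot}
\subsection{Setup}
Fix $r_0\in(0,1]$ with $|x_i-x_j|\ge10r_0$ on $[0,T]$ for $i\ne j$. We shift $\rho$ so that its singular points lie on the curves $X_j$. Set
\[
\zeta_j=\chi_{r_0}(x-x_j(t)),\qquad\xi_j=X_j-x_j,\qquad\Phi=x-\sum_j\zeta_j\xi_j,\qquad\hat\rho=\rho\circ\Phi,\qquad w=u-\hat\rho.
\]
Let $d=\min_j|x-X_j|$ and $\Omega=\{d\ge2\ell\}$. We use the weight and the convex function
\[
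\omega=\sum_j\zeta_j\big(1-\chi_\ell(x-X_j)\big)|x-X_j|+\Big(1-\sum_j\zeta_j\Big)\jp x,\qquad\beta(s)=\sqrt{1+s^2}-1.
\]
Below, $\beta$, $\beta'$, and $\beta''$ are evaluated at $w$. Define
\[
\Hc=\int\omega\beta,\qquad\Gc=\int_\Omega\frac\beta d,\qquad\eta_j=\int\zeta_j\,d(u-\mu),\qquad\Yc=\Hc+|\xi|^2+|\eta|^2.
\]

\begin{prop}\label{prop:Y}
We have $\Yc\lesssim\la\ell^{1/2}$ on $[0,T_*]$.
\end{prop}

The function $\Yc$ is absolutely continuous and $\Yc(0)\le C\ep$. By continuity, it suffices to prove the proposition on an initial interval where $\Yc\le\la^{-1}$. There $\Phi$ is a diffeomorphism, and it is a translation near each $X_j$. A change of variables and \eqref{eq:rho} give
\begin{equation}\label{eq:shift}
\|\hat\rho-\rho\|_{L^1}+\|(K*\rho)\circ\Phi-K*\hat\rho\|_{L^\infty}+\|K(\Phi-x_j)-K(\cdot-X_j)\|_{L^\infty}\le C|\xi|.
\end{equation}
The weight vanishes for $d\le\ell$, equals $d$ for $2\ell\le d\le r_0/2$, and is at least $cd$ on $\Omega$. Moreover,
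\begin{equation}\label{eq:weight}
\omega\le Cd,\qquad|\nabla\omega|\le C,\qquad|\nabla^2\omega(x)|+|H_\omega(x,y)|\le\frac C{\ell+d(x)},\qquad|\p_t\omega|\le C(1+|\dot\xi|).
\end{equation}
Since $w\ge-C$, we also have
\begin{equation}\label{eq:beta}
\beta\le|w|\le\beta+\sqrt{2\beta},\qquad|\beta'|\le\min(1,\sqrt{2\beta}),\qquad|u-\beta|\le C\min(1,u+\hat\rho).
\end{equation}
We collect the errors in the function $\Err$, equal to $\ell^{1/2}(1+D)$ on $\Tc$ and to $\ell^{-1}(1+\sqrt D)$ elsewhere. By Lemma \ref{lem:basic} and \eqref{eq:bad},
\begin{equation}\label{eq:Err}
\int_0^{T_*}\Err\,dt\le C\la\ell^{1/2}.
\end{equation}

For $t\in\Tc$, let $\beta^\sharp=\beta1_{\R^2\setminus\bigcup_j\Cc_j}$ and $\Sc=\int\beta^\sharp$. Propositions \ref{prop:MI} and \ref{prop:motion} give
\begin{equation}\label{eq:neck}
\frac1\ell\int_{\R^2\setminus\Omega}(u^\sharp+\hat\rho+\beta^\sharp)\lesssim\Err.
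\end{equation}
We need two bounds on $\Sc$:
\begin{equation}\label{eq:S}
\Sc\le C\delta,\qquad\Sc\le C\sqrt{\Gc\Hc}+O(\Err)\le\delta\Gc+O(\Yc+\Err).
\end{equation}
The first follows from \eqref{eq:halo} where $d\le\delta$, and from $\Hc\le\la^{-1}$ where $d>\delta$. The second follows from \eqref{eq:neck} and Cauchy--Schwarz.

\subsection{Estimate for the Saturation Term}
Write \eqref{eq:sat} as $\p_tu=\Delta u-\nabla\cdot(u\,K*u)+\nabla\cdot E$. By \eqref{eq:J},
\[
E=(1-q_\ep)u\,K*u=\nabla(P_\ep-u)+(q_\ep^{-1}-1)J.
\]
The second expression shows that $|\int\nabla\phi\cdot E|\le Ca\|\nabla^2\phi\|_{L^\infty}+C\sqrt{aD}\|\nabla\phi\|_{L^\infty}$, where $a=\ep^2\int_{\operatorname{supp}\nabla\phi}u^2$. We always have $a\le C$. If $t\in\Tc$ and $\phi$ is $\omega$ or $\zeta_j$, then $\operatorname{supp}\nabla\phi$ avoids the cores, and $a\lesssim L^{-1}$ by Lemma \ref{lem:cancel}. Hence, at all times,
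\begin{equation}\label{eq:E1}
\Big|\int\nabla\omega\cdot E\Big|+\Big|\int\nabla\zeta_j\cdot E\Big|\lesssim\Err.
\end{equation}
The first expression and \eqref{eq:riesz} give $|E|\le C\ep u^2$. Also $|1-\beta'|u^2+\beta''u^4\le Cu$. Therefore, by Young's inequality,
\begin{equation}\label{eq:E2}
\begin{split}
\int\omega\beta'\,\nabla\cdot E&=-\int\nabla\omega\cdot E+\int(1-\beta')\nabla\omega\cdot E-\int\omega\beta''\nabla w\cdot E\\
&\le\int\omega\beta''|\nabla w|^2+O(\Err).
\end{split}
\end{equation}

\subsection{Estimate for $\xi$ and $\eta$}
Let $t\in\Tc$ and $\Zc=\Yc^{1/2}+\Gc^{1/2}+\Gc$. We claim that
\begin{equation}\label{eq:ode}
|m_j-M_j|+|\dot\xi_j|+|\dot\eta_j|\le C\Zc+O(\Err).
\end{equation}
By \eqref{eq:beta} and Cauchy--Schwarz, applied separately on $\{d\le1\}$ and $\{d>1\}$, we have $\int_\Omega|w|/d\le C\Zc$. With \eqref{eq:shift} and \eqref{eq:neck}, this gives
\begin{equation}\label{eq:diff}
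\int\jp x^{-1}|u^\sharp-\rho|\le C\Zc+O(\Err).
\end{equation}
Since $\eta_j=\int_{\Cc_j}u-M_j+\int\zeta_j(u^\sharp-\rho)$, the bound on $m_j-M_j$ follows.

Next, we compare $A_j$ with the field in \eqref{eq:PD}. By Proposition \ref{prop:MI}, the part of $u^\sharp$ outside $\Omega$ contributes $O(\Err)$ to $A_j$. In the remaining terms we may replace each $b_i$ by $X_i$, at a cost of $C\ell^2$. Writing $u=\hat\rho+w$ on $\Omega$ and using \eqref{eq:shift}, we find
\[
\Big|A_j-(K*\rho)(x_j)-\sum_{i\ne j}M_iK(x_j-x_i)\Big|\le C\Zc+O(\Err).
\]
Since $\Gamma$ is locally Lipschitz, this bounds $\dot\xi_j$.

Finally, \eqref{eq:weak} applies to $\zeta_j$ by approximation. Together with \eqref{eq:sym}, it gives
\[
\dot\eta_j=\int f\,d(u-\mu)-\int\nabla\zeta_j\cdot E,\qquad f=\p_t\zeta_j+\Delta\zeta_j-\frac1{4\pi}\int H_{\zeta_j}(\cdot,y)\,d(u+\mu)(y),
\]
where $H_{\zeta_j}$ is extended by zero to the diagonal. We have $|f|\le C\jp x^{-1}$. Also $|\nabla f|\le C$ on each $B(x_i,r_0/2)$, because $\zeta_j$ is constant on $B(x_i,r_0)$. So \eqref{eq:diff}, \eqref{eq:E1}, Proposition \ref{prop:motion}, and the bound on $m_i-M_i$ complete the proof of \eqref{eq:ode}.

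\subsection{Estimate for $\Hc$}
Let $\mathcal R=\p_t\hat\rho-\Delta\hat\rho+(K*u)\cdot\nabla\hat\rho-\hat\rho^2$. The chain rule, \eqref{eq:PD}, and Proposition \ref{prop:LWP} give
\begin{equation}\label{eq:res}
\omega|\mathcal R|\le Ce^{-|x|/2}1_{\{d\ge\ell\}}\big(|K*u-(K*\mu)\circ\Phi|+|\xi|+|\dot\xi|\big).
\end{equation}
On the support of $\omega$, we have $\p_tw=\Delta w-\nabla\cdot(w\,K*u)+\hat\rho w-\mathcal R+\nabla\cdot E$. Multiplying by $\beta'$, we obtain
\[
\p_t\beta=\Delta\beta-\beta''|\nabla w|^2-\nabla\cdot(\beta\,K*u)+u(w\beta'-\beta)+\beta'(\hat\rho w-\mathcal R+\nabla\cdot E).
\]
Here $u(w\beta'-\beta)=u\beta/(1+\beta)\le C\beta$ and $\hat\rho w\beta'\le C\beta$. By \eqref{eq:E2},
\begin{equation}\label{eq:Hdot}
\dot\Hc\le\underbrace{\int\big(\p_t\omega+\Delta\omega+\nabla\omega\cdot K*u\big)\beta}_{\mathrm{Term}_1}+\underbrace{\int\omega|\beta'||\mathcal R|}_{\mathrm{Term}_2}+C\Hc+O(\Err).
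\end{equation}
We first estimate the two terms for $t\in\Tc$. At such times, Proposition \ref{prop:motion} and \eqref{eq:halo} give
\begin{equation}\label{eq:field}
K*u=\sum_jm_jK(\cdot-X_j)+K*u^\sharp+O(\ell^2)\qquad\text{on }\{d\ge\ell\}.
\end{equation}

\subsubsection{Estimate for $\mathrm{Term}_1$}
For $2\ell\le|x-X_j|\le r_0/2$,
\[
\Delta\omega+m_jK(x-X_j)\cdot\nabla\omega=\Big(1-\frac{m_j}{2\pi}\Big)\frac1d\le-\frac3d.
\]
The region $\ell\le d\le2\ell$ is controlled by \eqref{eq:neck}. In \eqref{eq:field}, write $u^\sharp=\beta^\sharp+(u^\sharp-\beta^\sharp)$. The second summand generates a bounded field, by \eqref{eq:beta} and \eqref{eq:riesz}. The first gives a quadratic remainder, and \eqref{eq:sym} and \eqref{eq:weight} show that
\[
\Big|\int\beta^\sharp\,\nabla\omega\cdot K*\beta^\sharp\Big|\le C\Sc\int\frac{\beta^\sharp}{\ell+d}\le C\Sc\Gc+O(\Err).
\]
By \eqref{eq:ode}, $|\p_t\omega|\le C(1+\Gc)+O(\Err)$. Using \eqref{eq:S}, we conclude that
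\begin{equation}\label{eq:T1}
\mathrm{Term}_1\le-3\Gc+C\Sc(1+\Gc)+O(\Err)\le(-3+C\delta)\Gc+O(\Yc+\Err).
\end{equation}

\subsubsection{Estimate for $\mathrm{Term}_2$}
By \eqref{eq:shift}, \eqref{eq:beta}, \eqref{eq:ode}, and \eqref{eq:field}, the bracket in \eqref{eq:res} is at most
\[
\big(C\Zc+O(\Err)\big)(1+d^{-1})+|K|*\big(\beta^\sharp+\sqrt{2\beta^\sharp}\big).
\]
For the first part, we split the integral at $d=2\ell$ and $d=\delta^2$ and use \eqref{eq:beta} to get
\[
\int_{\{d\ge\ell\}}e^{-|x|/2}(1+d^{-1})|\beta'|\le C\delta\min(1,\Gc^{1/2})+O(\ell+\Yc^{1/2}).
\]
Since $\ell+\Yc^{1/2}=o(1)$, Young's inequality bounds the product of this quantity with $C\Zc+O(\Err)$ by $C\delta\Gc+O(\Yc+\Err)$.

For the second part, $\int e^{-|x|/2}|K|*\beta^\sharp\le C\Sc$. The kernel $e^{-|x|/2}|x-y|^{-1}\jp y^{-1/2}$ defines a bounded operator on $L^2$: Young's inequality applies where $|x-y|\le1$, and the rest is Hilbert--Schmidt. Hence
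\[
\int e^{-|x|/2}\sqrt{\beta^\sharp}\,\big(|K|*\sqrt{\beta^\sharp}\big)\le C\int\jp y\beta^\sharp\le C(\Sc+\Hc).
\]
With \eqref{eq:S}, we obtain
\begin{equation}\label{eq:T2}
\mathrm{Term}_2\le C\delta\Gc+O(\Yc+\Err).
\end{equation}

\subsection{Conclusion of Proof}
For $t\in\Tc$, \eqref{eq:ode} and $\Yc\le\la^{-1}$ give $\frac d{dt}(|\xi|^2+|\eta|^2)\le\delta\Gc+O(\Yc+\Err)$. Adding \eqref{eq:Hdot}, \eqref{eq:T1}, and \eqref{eq:T2}, and taking $\delta$ small, we find
\[
\dot\Yc\le(-3+C\delta)\Gc+O(\Yc+\Err)\le O(\Yc+\Err).
\]
For a.e.\ $t\notin\Tc$ we have $\dot X_j=0$, so $|\dot\xi|\le C$, and $|\dot\eta|\le C(1+\sqrt D)$. Writing $u=\beta+(u-\beta)$ and symmetrizing gives $\mathrm{Term}_1\le C/\ell$, while \eqref{eq:res} gives $\mathrm{Term}_2\le C$. So $\dot\Yc\lesssim\Yc+\Err$ at these times as well. Gronwall's inequality and \eqref{eq:Err} prove Proposition \ref{prop:Y}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf}
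We improve the two inequalities in \eqref{eq:boot} on $[0,T_*]$.

\begin{description}[leftmargin=0pt]
\item[Estimate for $\|u-\mu\|_*$:]
Let $f$ be supported in $B_{2\la}$, with $|f|+|\nabla f|\le C$. The function $\tilde f=f-\sum_jf(X_j)\zeta_j$ satisfies $|\tilde f|\le C\min(1,d)$. By \eqref{eq:shift}, \eqref{eq:beta}, and Proposition \ref{prop:Y},
\[
\Big|\int f\,d(u-\mu)\Big|\le C(|\eta|+|\xi|+\ell)+\int_\Omega|\tilde f||w|\le C\big(\ell+\sqrt{\la\Yc}\big)\lesssim\la\ell^{1/4}.
\]
Take $f=\chi_\la$. Since $u$ and $\mu$ have equal mass, \eqref{eq:rho} gives $\int(1-\chi_\la)\,d(u+\mu)\lesssim\la\ell^{1/4}$. Splitting a general test function by means of $\chi_\la$, we conclude that
\begin{equation}\label{eq:final}
\sup_{0\le t\le T_*}\|u(t)-\mu(t)\|_*\le\ell^{1/5}.
\end{equation}

\item[Estimate for $\E$:]
If $t\le\la^{-1/2}$, put $s=0$. Otherwise, Lemma \ref{lem:basic} and \eqref{eq:bad} provide a time $s\in\Tc\cap[t-\la^{-1/2},t]$ with $D(s)\le\la^2$. At this time, splitting at $d=\la^{-2}$ and using Propositions \ref{prop:MI} and \ref{prop:Y}, we get
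\[
\Sc\lesssim\la^{-3}(1+D)+\la^2\Hc=o(1).
\]
By \eqref{eq:shift} and \eqref{eq:beta}, $\int\zeta_j|u^\sharp-\rho|=o(1)$. Since $\eta_j=o(1)$, it follows that $\int_{\Cc_j}u(s)=M_j(s)+o(1)$. So Lemma \ref{lem:upper} applies with $u_j=u1_{\Cc_j}$, $f_1=\beta^\sharp$, and $f_2=u^\sharp-\beta^\sharp$. It also applies when $s=0$. In both cases, because $W$ is Lipschitz,
\[
\E(t)\le\E(s)\le-\la W(t)+o(\la),
\]
uniformly for $t\le T_*$.
\end{description}

Both inequalities in \eqref{eq:boot} are thus strict on $[0,T_*]$ for small $\ep$, and $T_*=T$ by continuity. Now \eqref{eq:final} is \eqref{eq:main} with $\gamma=\theta/5$, which depends only on $\Mt$.

We have proved \eqref{eq:main} for every solution in the sense of Definition \ref{def:sol}. Two solutions with the same data are therefore limits of the same family $u_\ep$, and they coincide. The existence of a maximal solution and the continuation criterion follow from Proposition \ref{prop:LWP}. \qed

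\end{document}
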